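\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathscr{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
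\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{|\!|\!| #1 |\!|\!|}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}}

\title[The damping threshold for singular systems]{The sharp damping threshold for systems of singular SPDEs with multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the system
\[
(\partial_t-\Delta)u=-|u|^{m-1}u+\sigma(u)\xi
\]
for a vector-valued $u$ on the torus. Here $\sigma$ is bounded together with its derivatives, and $\xi$ is a Gaussian noise of parabolic regularity just below $\alpha-2$, with $0<\alpha\le\frac12$. Almost surely, all solutions are global and come down from infinity if $m>\frac1\alpha-1$. For $\alpha=\frac12$ they are global without any damping. In particular, the vector-valued generalised parabolic Anderson model on the three-dimensional torus is globally well-posed. Both thresholds are sharp: for every $\alpha<\frac12$ we construct systems of this form with exploding solutions, without damping and with any $m\le\frac1\alpha-1$.

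All these statements follow from an effective equation for large solutions, in which the renormalised noise term is replaced by a deterministic drift of size $|\nabla u|^{2-2\alpha}$.
\end{abstract}

\maketitle

\section{Introduction}

Regularity structures \cite{Hai14,BHZ19,CH16,BCCH21} give a local solution theory for equations of the form
\begin{equation}\label{e:gPAM}
(\partial_t-\Delta)u=\sigma(u)\xi ,
\end{equation}
where $\xi$ is a random distribution of parabolic regularity $\alpha-2$ with $\alpha>0$. For $\alpha\le1$ the product has to be renormalised. The best known example is the generalised parabolic Anderson model, in which $\xi$ is a spatial white noise in dimension two or three. Equation \eqref{e:gPAM} is the parabolic counterpart of a rough differential equation, and the two local theories are closely parallel.

The global theories are not. A rough differential equation whose coefficient is bounded together with its derivatives never explodes. Bonnefoi, Chandra, Moinat and Weber \cite{BCMW22} showed that a damping term $-|Y|^{m-1}Y$ then makes its solution $Y$ ``come down from infinity'': at positive times it obeys a bound which does not involve the initial datum. This holds for every $m>1$, every regularity of the driver and any number of components. The local expansion of a solution to \eqref{e:gPAM}, in contrast, contains powers of a generalised gradient. The resulting estimates are superlinear in $u$, even for bounded $\sigma$.

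For scalar equations this difficulty has been overcome with the maximum principle. Chandra, de Lima Feltes and Weber \cite{CFW26} and Shen, Zhu and Zhu \cite{SZZ26} treated $\alpha$ close to $1$ by rewriting the worst terms as transport terms. With this idea Esquivel and Weber \cite{EW26} proved coming down from infinity for $m>\eps_\alpha(\frac2\alpha-1)$, where $\eps_\alpha$ is slightly less than $1$. Esquivel and Schwarzfischer \cite{ES26} obtained global bounds for \eqref{e:gPAM} for all $\alpha>0$ by comparison with solutions started from constants, and Sauer and Steele \cite{SS26} extended this to the generalised KPZ equation. See also \cite{BC26} for the sine-Gordon model.

Neither the transport argument nor comparison is available for systems. Chevyrev and Gubinelli \cite{CG25} do cover systems, but for bounded $\sigma$ they need a damping exponent of order $\alpha^{-2}$ (see the discussion in \cite{EW26}). They ask whether this gap between ordinary and partial differential equations can be closed. We show that it cannot, and we find the exact amount of damping that is needed for Gaussian noise.

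Let $\T^d=(\R/2\pi\mathbb Z)^d$. We consider $\R^k$-valued solutions of
\begin{equation}\label{e:main}
(\partial_t-\Delta)u=-\nu|u|^{m-1}u+\sum_{\mu=1}^N\sigma_\mu(u)\xi_\mu\quad\text{on }\R_+\times\T^d,\qquad u(0)=u_0,
\end{equation}
where $m>1$ and $\nu\in\{0,1\}$. We write $z=(t,x)$ and $|z|=\max\{|t|^{1/2},|x|\}$. Throughout,
\[
0<\alpha\le\tfrac12,\qquad q=2-2\alpha,\qquad m_*=\tfrac1\alpha-1 .
\]

\begin{assumption}[Bounded coefficients]\label{a:sigma}
The maps $\sigma_\mu\colon\R^k\to\R^k$ are smooth, and they are bounded together with each of their derivatives.
\end{assumption}

\begin{assumption}[Gaussian noise]\label{a:noise}
The $\xi_\mu$ are independent copies of a centred stationary Gaussian distribution on $\R\times\T^d$ whose law is invariant under $x\mapsto-x$. Its covariance is a signed measure $\cC$ with
\begin{equation}\label{e:cov}
|\cC|\big(\{z':|z'-z|\le r\}\big)\le C_\xi\,r^{d-q}\qquad\text{for all $z$ and $r\le1$}.
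\end{equation}
If the noise is given the degree $\alpha-2-\kappa$, with $\kappa>0$ small, the BPHZ models of its mollifications converge in every $L^p(\Omega)$, $p<\infty$.
\end{assumption}

Condition \eqref{e:cov} says that the covariance is no more singular than $|z|^{2\alpha-4}$. The last condition is the usual input of the local theory, and is supplied by the general results of \cite{CH16,HS24}. Spatial white noise on $\T^3$ satisfies Assumption~\ref{a:noise} with $\alpha=\frac12$. (For a time-independent noise, \cite{CH16} is applied on $\T^d$ with the kernel integrated over time.) Solutions are always the renormalised solutions recalled in Section~\ref{s:solutions}.

\begin{theorem}[Global existence and coming down from infinity]\label{t:global}
Let Assumptions~\ref{a:sigma} and~\ref{a:noise} hold. There are a deterministic constant $C$ and a random variable $\fM$ with finite moments of all orders such that almost surely, simultaneously for all H\"older continuous $u_0$, the following holds.
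\begin{enumerate}
\item If $\nu=1$ and $m>m_*$, the solution of \eqref{e:main} is global, and
\begin{equation}\label{e:cdfi}
\|u(t)\|_\infty\le C\max\big\{t^{-\frac1{m-1}},\fM\big\},\qquad t\in(0,1].
\end{equation}
\item If $\nu=0$ and $\alpha=\frac12$, the solution of \eqref{e:main} is global, and
\begin{equation}\label{e:linear}
\|u(t)\|_\infty\le C\max\big\{\|u_0\|_\infty,\fM\big\},\qquad t\in[0,1].
\end{equation}
\end{enumerate}
\end{theorem}

\begin{corollary}
Under Assumption~\ref{a:sigma}, the generalised parabolic Anderson model on $\T^3$ is almost surely globally well-posed, for any number of components. With the damping term it comes down from infinity for every $m>1$.
\end{corollary}

For the converse we need a noise which saturates \eqref{e:cov}.

\begin{assumption}[Power-law correlations]\label{a:power}
On $\{|z|\le1\}$ the measure $\cC$ has a density $\cC_0+O(1)$, where $\cC_0$ is positive, radial in $x$, and satisfies $\cC_0(r^2t,rx)=r^{2\alpha-4}\cC_0(t,x)$ for $r>0$.
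\end{assumption}

Assumptions~\ref{a:noise} and~\ref{a:power} can be met for every $d\ge2$ and every $\alpha$. It suffices to convolve space-time white noise with the kernel $(t^2+|x|^4)^{-(d+6-2\alpha)/8}$, cut off smoothly and symmetrically at distance one.

\begin{theorem}[Explosion]\label{t:blowup}
Let $d\ge2$, $\alpha<\frac12$ and $k=N=d+1$, and let Assumptions~\ref{a:noise} and~\ref{a:power} hold. Suppose that $\nu=0$, or that $\nu=1$ and $m\le m_*$. Then there is a deterministic $\sigma$ satisfying Assumption~\ref{a:sigma} with the following property. Almost surely, there are a smooth $u_0$ and a time $T\in(0,1]$ such that the solution of \eqref{e:main} exists on $[0,T)$ and
\[
C^{-1}(T-t)^{-\frac{\alpha}{1-2\alpha}}\le\|u(t)\|_\infty\le C(T-t)^{-\frac{\alpha}{1-2\alpha}},\qquad t\in[0,T).
\]
\end{theorem}

For noises with power-law correlations the two theorems decide all cases, including the critical exponent $m=m_*$.

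\begin{remark}[On the exploding data]
The datum in Theorem~\ref{t:blowup} depends on the realisation of the noise. The theorem thus excludes any event of positive probability on which all solutions are global. We do not prove that a fixed deterministic datum explodes with positive probability.
\end{remark}

\begin{remark}[On the exponent $m_*$]
Let $K$ be the truncated heat kernel. For $y\in\R^k$ and $p\in\R^{k\times d}$ set
\begin{equation}\label{e:H}
\cH(y,p)=\sum_\mu D\sigma_\mu(y)\int_{z\ne0}K(z)\Big(\frac{\sigma_\mu(y+px)+\sigma_\mu(y-px)}2-\sigma_\mu(y)\Big)\cC(dz).
\end{equation}
This function is of size $|p|^q$. We prove that a local average $v$ of a large solution approximately solves
\begin{equation}\label{e:effective}
(\partial_t-\Delta)v=-\nu|v|^{m-1}v+\cH(v,\nabla v).
\end{equation}
A damped solution of size $M$ varies on the length scale $M^{-(m-1)/2}$. The last term is then of size $M^{q(m+1)/2}$, which is much smaller than $M^m$ exactly when $m>m_*$. For $\alpha=\frac12$ the drift $\cH$ grows at most linearly, and no damping is needed.
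\end{remark}

\begin{remark}[On the role of the noise]
The estimates of \cite{CG25,EW26} hold for every model. Ours use the law of the noise: $\fM$ depends on the model norm and also on the Gaussian bounds in Lemma~\ref{l:modulated}. The threshold $m_*$ is sharp over the class in Assumption~\ref{a:noise}, but we do not claim this for each member of the class. For instance, $\cH$ vanishes if the noise is white in time.
\end{remark}

As in \cite{MW20,BCMW22}, we regularise the equation at a scale which depends on the solution and apply an ODE estimate to the result. The new point is the bound on the regularised noise term. Let $L$ be the scale on which $u$ varies by order one. On this scale the noise is a perturbation of relative size $L^\alpha$, and the local theory bounds averages of $\sigma(u)\xi$ by $L^{\alpha-2}$. This leads to the condition $m>\frac2\alpha-1$.

We go further by working on scales much larger than $L$. There $\sigma(u)$ oscillates and its Taylor expansion is useless, but $u$ itself is close to an affine function $P$. For fixed $P$ the Gaussian field $\sigma(P)\xi$ averages out at least as well as \eqref{e:cov} predicts for $\xi$, however steep $P$ is. Affine functions form a finite-dimensional family, so this holds for all $P$ at once. A bootstrap then removes the term of first order in the noise. The term of second order concentrates around its expectation $\cH$, of size $L^{2\alpha-2}$. All further terms are negligible by the local theory. For this reason only trees with one or two noises are ever examined, however small $\alpha$ is.

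Several other ingredients have precedents. Improving an affine approximation on large scales is the principle of regularity theory in homogenisation \cite{AL87,GNO20}. Stochastic estimates which are uniform in a frozen parameter are used for quasilinear equations in \cite{OW19}, and Lemma~\ref{l:freeze} is a variant of the reconstruction argument \cite{Hai14,CZ20}. In Theorem~\ref{t:blowup} we first prescribe a self-similar solution and then build the nonlinearity around it, as Tao \cite{Tao16} did for wave systems. Its unstable modes are removed by a topological argument in the tradition of \cite{BK94,MZ97}.

\subsection{Outline of paper}
Section~\ref{s:rs} recalls the local theory and restates its estimates at an arbitrary small scale. Section~\ref{s:averaging} contains the Gaussian estimates and the derivation of the effective equation, Proposition~\ref{p:effective}. Both theorems are deduced from this proposition in Section~\ref{s:proofs}.

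\subsection{Notation}
We write $\cL=\partial_t-\Delta$ and $\jb y=(1+|y|^2)^{1/2}$, and $G$ is the heat kernel on $\R^d$. Functions on $\T^d$ are regarded as periodic functions. The gradient $\nabla$ is spatial. For a space-time derivative $D^j$, the length $|j|$ counts time derivatives twice. The backward cylinder at $z=(t,x)$ is
\[
Q(z,r)=\{z':t'\le t,\ |z'-z|\le r\}.
\]
Sums over the noise index are often suppressed. The symbols $\lesssim$ and $O(\cdot)$ hide deterministic constants, which may depend on the parameters of the equation, on $\sigma$ and on the law of the noise.

\section{Regularity structures}\label{s:rs}

\subsection{Kernels and test functions}
Let $\cB$ be the set of smooth functions supported in $\{t\ge0,\ |z|\le1\}$ with $C^{d+2}$ norm at most one. Put $\phi_r(z)=r^{-d-2}\phi(t/r^2,x/r)$, and for a distribution $F$ set
\[
\|F\|_r(z)=\sup_{\phi\in\cB}|\phi_r*F(z)|.
\]
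This depends only on $F$ in $Q(z,r)$.

We use the following convention on domains. When an estimate involves scales up to $r$ and the domains are omitted, the left side is a supremum over a set $D$, and the right side is a supremum over $\bigcup_{z\in D}Q(z,Cr)$. In particular, no information from later times is used. For example, a partition of unity gives
\begin{equation}\label{e:monotone}
\|F\|_{r'}\lesssim\|F\|_r\qquad\text{for }r'\ge r.
\end{equation}

Fix a truncation $K$ of $G$ as in \cite[Sections~5 and~7]{Hai14}. It is even in $x$, supported in $\{t\ge0,\ |z|\le1\}$, equal to $G$ near the origin and smooth elsewhere. Then $\cL K=\delta_0-\rho$, where $\rho$ is a multiple of an element of $\cB$ and has integral one. We set $K_r(z)=r^{-d}K(t/r^2,x/r)$ and $u_r=\rho_r*u$. Thus
\begin{equation}\label{e:split}
u=u_r+K_r*\cL u .
\end{equation}
Since $K_{r'}-K_r$ is smooth, it follows that
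\begin{equation}\label{e:increment}
|D^j(u_r-u_{r'})(z)|\lesssim r^{2-|j|}\,\|\cL u\|_{r'}(z)\qquad\text{for }r\le r'\le2r.
\end{equation}

\subsection{Models and solutions}\label{s:solutions}
We use the regularity structure associated with \eqref{e:gPAM} in \cite{Hai14,BHZ19}. It is generated by polynomials, an integration map $\cI$, and symbols $\Xi_\mu$ of degree $\alpha-2-\kappa$. The small number $\kappa=\kappa(\alpha)$ is fixed in the proof of Proposition~\ref{p:effective}. Choose $\gamma<2$ such that
\[
\gamma':=\gamma+\alpha-2-\kappa>0.
\]
Let $(\Pi,\Gamma)$ be the BPHZ model for the kernel $K$, and let $\cR$ be its reconstruction operator. For a function $w$ of parabolic H\"older regularity $\gamma$, we write $\cT w=w\mathbf 1+\nabla w\cdot X$ for its lift to $\cD^\gamma$. We denote by $\fN\ge1$ a random variable with finite moments of all orders which bounds the norm of the model on $[-2,2]\times\R^d$. It will be enlarged once, in Lemma~\ref{l:modulated}.

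We recall the outcome of the fixed point argument in \cite[Section~7]{Hai14}. For each H\"older continuous $u_0$ there is a unique maximal solution $u=\cR U$, continuous on $[0,T_*)\times\T^d$. The modelled distribution $U$ is function-like and belongs to $\cD^\gamma$ on compact subintervals of $(0,T_*)$. The difference $U-\cI(\sigma(U)\Xi)$ takes values in the polynomials, and
\begin{equation}\label{e:BF}
\cL u=B+F,\qquad B=-\nu|u|^{m-1}u,\qquad F=\cR(\sigma(U)\Xi).
\end{equation}
The limited smoothness of the damping is harmless here, because $B$ is a locally Lipschitz function of $u\in L^\infty$ and $\gamma<2$. The time $T_*$ is lower semicontinuous in $u_0$, and $u(t)$ is continuous in $u_0$ for $t<T_*$. The solution can be continued as long as one of its spatial H\"older norms stays bounded.

We need only one property of the renormalisation. Let $\xi^\eta$ be the noise mollified at scale $\eta$ with an even mollifier, let $\cC_\eta$ be its covariance, and let $c_\eta=\int K\,d\cC_\eta$. The BPHZ constant of $\Xi_\mu\cI(\Xi_{\mu'})$ is $-\delta_{\mu\mu'}c_\eta$. Those of $X_i\Xi_\mu\cI(\Xi_{\mu'})$ and $\Xi_\mu\cI(X_i\Xi_{\mu'})$ vanish by reflection symmetry.

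\subsection{Calculus at a small scale}
Fix a small $L>0$. We write $A\preceq A'$ if
\[
A\le C\,\fN^{C}L^{-C_0\kappa}A',
\]
where $C$ is deterministic and $C_0$ is an absolute constant. In particular $\log(1/L)\preceq1$.

\begin{definition}
Let $\bar\gamma=\gamma$ if $f$ is function-like, and $\bar\gamma=\gamma'$ if $f=g\Xi$ with $g$ function-like. For a set $D$ put
\[
\nn f_{L,D}=\sup_{z\in D}\max_{\beta<\bar\gamma}L^\beta|f(z)|_\beta
+\sup_{\substack{z,z'\in D\\0<|z-z'|\le L}}\max_{\beta<\bar\gamma}L^{\bar\gamma}\frac{|f(z)-\Gamma_{zz'}f(z')|_\beta}{|z-z'|^{\bar\gamma-\beta}} .
\]
For function-like $f$, the seminorm $[f]_{L,D}$ is defined in the same way, except that $|f(z)|_0$ in the first term is replaced by
\[
\sup\{|\cR f(z)-\cR f(z')|:z'\in D,\ |z-z'|\le L\}.
\]
A time interval $I$ in place of $D$ stands for $I\times\R^d$.
\end{definition}

Let $\cK$ be the integration operator of \cite[Theorem~5.12]{Hai14}. For $r\le1$ define
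\[
\cK_rf=\cK f-\cT\big((K-K_r)*\cR f\big),
\]
with the terms of degree at least $\gamma$ discarded. A polynomial-valued element of $\cD^\gamma$ is determined by its reconstruction. Hence $\cK_rf$ is the only element of $\cD^\gamma$ which differs from $\cI f$ by a polynomial and has reconstruction $K_r*\cR f$. In particular it depends on $f$ only locally. By \eqref{e:split}, every solution satisfies, at times larger than $r^2$,
\begin{equation}\label{e:decomposition}
U=\cT u_r+\cK_r(\sigma(U)\Xi)+\cT(K_r*B).
\end{equation}

\begin{lemma}\label{l:calculus}
Let $V,W\in\cD^\gamma$ be function-like, let $f=W\Xi_\mu$, and let $L\le r\le1$.
\begin{enumerate}
\item[(a)] $\nn{VW}_L\preceq\nn V_L\nn W_L$ and $\nn f_L\preceq L^{\alpha-2}\nn W_L$.
\item[(b)] If $g$ is bounded together with its derivatives and $[V]_L\lesssim1$, then $\nn{g(V)}_L\preceq1$.
\item[(c)] $\|\cR f\|_r\preceq\nn f_L$.
\item[(d)] $\nn{\cK_rf}_L\preceq r^2\nn f_L$ and $\nn{\cT(K_r*B)}_L\lesssim r^2\|B\|_\infty$.
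\end{enumerate}
\end{lemma}

\begin{proof}
Dilate space-time by $L^{-1}$ and rescale the components of degree $\beta$ by $L^\beta$. This does not increase the norm of the model, and it turns $\nn\cdot_L$ into the usual norm. Then (a) is the multiplication theorem \cite[Theorem~4.7]{Hai14}. Statement (b) is the composition theorem \cite[Theorem~4.16]{Hai14}, applied near $z$ to $g(y+\cdot)$ and $V-y\mathbf 1$ with $y=\cR V(z)$. Statement (c) follows from the local reconstruction bound \cite[Theorem~3.10 and Proposition~7.2]{Hai14} and \eqref{e:monotone}.

For (d) we use the Schauder estimate: $\cK$ maps $\cD^{\gamma'}$ boundedly into $\cD^{\gamma'+2}$, also when both norms are restricted to times before a given one \cite[Theorems~5.12 and~7.1]{Hai14}. Let $\nn f_L=1$ and take first $r=L$. Fix $z$, and consider only times up to that of $z$. Multiply $f$ by a smooth cutoff which equals one on $Q(z,3L)$ and vanishes outside $Q(z,4L)$. The product $\tilde f$ has usual $\cD^{\gamma'}$ norm $\preceq L^{-\gamma'}$, because at distances above $L$ the increment bounds follow from the pointwise ones. So $\cK\tilde f$ has $\cD^{\gamma'+2}$ norm $\preceq L^{-\gamma'}$.

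By (c) and the small support of $\tilde f$, we have $|D^j(K-K_L)*\cR\tilde f|\preceq L^{2-|j|}$. The Taylor lift of this function to order $\gamma'+2$ therefore satisfies the increment bounds with a constant $\preceq L^{-\gamma'}$ as well. Hence so does $\cK_L\tilde f$, before truncation. Now $\cK_L\tilde f$ vanishes outside $Q(z,5L)$. Comparing with a point at distance $6L$ gives $|\cK_L\tilde f|_\beta\preceq L^{2-\beta}$. These bounds persist under truncation, and $\cK_L\tilde f=\cK_Lf$ on $Q(z,L)$. This proves the claim for $r=L$.

For larger $r$, add the lifts of $(K_{2h}-K_h)*\cR f$ over the dyadic scales $h$ between $L$ and $r$. By (c), each has norm $\preceq h^2$. The bound on $K_r*B$ is the classical Schauder estimate, since $\gamma<2$.
\end{proof}

For smooth models, $\cR f(z)=(\Pi_zf(z))(z)$. Using the constants listed in Section~\ref{s:solutions} and the convergence of the models, we obtain for deterministic smooth $f,g$
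\begin{equation}\label{e:BPHZ}
\cR\big(\cT g\;\cK_r(\cT f\,\Xi_{\mu'})\,\Xi_\mu\big)
=\lim_{\eta\to0}\Big(g\,\xi^\eta_\mu\,K_r*(f\xi_{\mu'}^\eta)-\delta_{\mu\mu'}c_\eta\,gf\Big).
\end{equation}
After pairing with a test function, the limit holds in $L^2(\Omega)$.

\section{Modulated noise, averaging, and remainder estimates}\label{s:averaging}

\subsection{The effective drift}
Since $|K(z)|\lesssim|z|^{-d}$, condition \eqref{e:cov} gives
\begin{equation}\label{e:shell}
\int_{h/2\le|z|\le h}(|K|+|K_r|)\,d|\cC|\lesssim h^{-q}\qquad\text{for }h,r\le1 .
\end{equation}
The second difference in \eqref{e:H} is $O(\min\{1,|p|^2|x|^2\})$, and so is its derivative in $y$. Its derivative in $p$ is $O(|x|\min\{1,|p||x|\})$. Summing over dyadic $h$, and using $1\le q<2$, we find
\begin{equation}\label{e:Hbounds}
|\cH(y,p)|+|\partial_y\cH(y,p)|\lesssim|p|^q,\qquad|\partial_p\cH(y,p)|\lesssim\jb p^{q-1}\log(2+|p|).
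\end{equation}

\subsection{Modulated noise}
For a smooth $\R^k$-valued function $w$ define the distribution
\[
\cQ_r(w)=\sum_{\mu,\mu'}\cR\Big(D\sigma_\mu(\cT w)\,\cK_r\big(\sigma_{\mu'}(\cT w)\Xi_{\mu'}\big)\,\Xi_\mu\Big).
\]
It is the term of second order in the expansion of $F$ around $w$. The point of the next lemma is that its bounds are almost independent of the slope $p$.

\begin{lemma}\label{l:modulated}
After enlarging $\fN$, the following holds almost surely. Let $z=(t,x)\in[-1,2]\times\R^d$, $y\in\R^k$ and $p\in\R^{k\times d}$, and put $P(x')=y+p(x'-x)$. Then for all $r\in\{1,\frac12,\frac14,\dots\}$
\begin{align}
\|\sigma_\mu(P)\xi_\mu\|_r(z)+\|D\sigma_\mu(P)\xi_\mu\|_r(z)&\le\fN\,\big(\jb y\jb p/r\big)^\kappa\,r^{\alpha-2},\label{e:first}\\
\|\cQ_r(P)-\cH(P,p)\|_r(z)&\le\fN\,\big(\jb y\jb p/r\big)^\kappa\,r^{-q}.\label{e:second}
\end{align}
\end{lemma}

\begin{proof}
\textbf{Part 1: Variances.}
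Let $f,g$ be deterministic smooth functions bounded by one. Let $\psi$ be smooth, bounded by $r^{-d-2}$, and supported in a ball of radius $O(r)$. By \eqref{e:cov},
\[
\E\langle g\xi_\mu,\psi\rangle^2\lesssim r^{-d-2}r^{d-q}=r^{2\alpha-4}.
\]
Next pair the expression under the limit in \eqref{e:BPHZ} with $\psi$ and subtract the expectation. The result lies in the second Wiener chaos. In Wick's formula for its variance, the crossed pairing is bounded by the parallel one, by Cauchy--Schwarz. Writing $\check K_r(z)=K_r(-z)$, the variance is thus at most a constant times
\[
r^{-d-2}r^{d-q}\,\big\||K_r|*|\check K_r|*|\cC_\eta|\big\|_\infty
\lesssim r^{-2-q}\sum_{h'\le h\le r}h^{-q}(h')^2\lesssim r^{-2q}.
\]
Here the sum is dyadic. We used that $|K_r|\lesssim\sum_{h\le r}h^{-d}1_{\{|z|\le h\}}$, and that $\cC_\eta$ satisfies \eqref{e:cov} uniformly in $\eta$. Both variance bounds involve only the supremum norms of $f$, $g$ and $\psi$.

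\step{Part 2: The expectation.}
The expectation of the mollified version of $\cQ_r(P)$ is the function
\[
\sum_\mu D\sigma_\mu(P)\Big[\int K_r(z')\big(\sigma_\mu(P-px')-\sigma_\mu(P)\big)\cC_\eta(dz')-\sigma_\mu(P)\int(K-K_r)\,d\cC_\eta\Big].
\]
By reflection symmetry, the first difference can be replaced by the second difference in \eqref{e:H}. For fixed $p$ the region $|z'|\le h$ then contributes $O(h^{2-q})$, uniformly in $\eta$, so we may let $\eta\to0$. The kernel $K-K_r$ vanishes on a ball of radius comparable to $r$, and \eqref{e:shell} gives $\int|K-K_r|\,d|\cC|\lesssim r^{-q}$. Therefore
\[
|\E\cQ_r(P)-\cH(P,p)|\lesssim r^{-q},
\]
uniformly in $y$ and $p$.

\step{Part 3: Suprema.}
Let $Z(\phi,y,p)$ be one of the centred random variables above, tested against $\phi_r(z-\cdot)$ and divided by $r^{\alpha-2}$ or $r^{-q}$ respectively. If we allow $\phi$ to be supported in $\{|z|\le2\}$, we may restrict $z$ to a grid of $O(r^{-d-2})$ points. Recentring $P$ at a grid point changes $\jb y$ by a factor $O(\jb p)$.

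Derivatives of $Z$ in $(y,p)$ have the same form as $Z$, with other bounded functions $f,g$. We use Part~1, the equivalence of moments in a fixed chaos, and the Sobolev embedding. They show that the supremum of $|Z(\phi,\cdot)|$ over any unit cube in $(y,p)$ has $L^n(\Omega)$ norm at most $C_n\|\phi\|_\infty$, for every $n$.

Every admissible $\phi$ is a fixed cutoff times a Fourier series with coefficients $O(\jb j^{-d-2})$, $j\in\mathbb Z^{d+1}$. These are summable, so the moment bounds also hold with the supremum over $\phi$ inside. Finally, multiply by $(\jb y\jb p/r)^{-\kappa/2}$, raise to a large power, and sum over the cubes, the grid points and the dyadic $r$. The sum has finite expectation for every sufficiently large power. This proves the lemma.
\end{proof}

We now replace the affine function by a nearly affine one, which may depend on the noise in any way. For smooth $w$ let $P_z(x')=w(z)+\nabla w(z)(x'-x)$, and put
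\[
E_w(h)=\sup_{|z-z'|\le h}|w(z')-P_z(x')| .
\]

\begin{lemma}\label{l:freeze}
Let $w$ be smooth on a time interval contained in $[0,1]$, with $|w|+|\nabla w|\lesssim L^{-1}$. Then for $L\le r\le1$
\[
\|\sigma(w)\xi\|_r\preceq r^{\alpha-2}+\sum_{h=r,\,r/2,\,r/4,\dots}h^{\alpha-2-\kappa}E_w(Ch).
\]
\end{lemma}

\begin{proof}
Fix $z$ and $\psi=\phi_r(z-\cdot)$ with $\phi\in\cB$. For each $h$ take a smooth partition of unity $(\chi_i^h)$ at parabolic scale $h$. If the support of $\chi_i^h$ meets $Q(z,r)$, let $P_i^h$ be the Taylor polynomial of $w$ at a point of the intersection. Put $\Sigma^h=\sum_i\chi_i^h\sigma(P_i^h)$. Since $w$ is smooth, the pairing of $(\Sigma^h-\sigma(w))\xi$ with $\psi$ is of order $h^{\alpha-\kappa}$ and tends to zero. The pairing of $\Sigma^r\xi$ with $\psi$ is $\preceq r^{\alpha-2}$ by \eqref{e:first}. Moreover,
\[
\Sigma^h-\Sigma^{2h}=\sum_{i,i'}\chi_i^h\chi_{i'}^{2h}\int_0^1D\sigma\big(\vartheta P_i^h+(1-\vartheta)P_{i'}^{2h}\big)(P_i^h-P_{i'}^{2h})\,d\vartheta .
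\]
There are $O((r/h)^{d+2})$ nonzero terms, and in each the argument of $D\sigma$ is affine. The affine function $P_i^h-P_{i'}^{2h}$ is bounded by $2E_w(Ch)$ on a spatial ball of radius $h$, so its gradient is $O(E_w(Ch)/h)$. Hence $\psi\chi_i^h\chi_{i'}^{2h}(P_i^h-P_{i'}^{2h})$ is $O((h/r)^{d+2}E_w(Ch))$ times a test function at a scale comparable to $h$. Apply \eqref{e:first} to each term and sum.
\end{proof}

\subsection{The main remainder estimate}
The following proposition is the rigorous form of \eqref{e:effective}. Recall $B$ and $F$ from \eqref{e:BF}.

\begin{proposition}[Effective equation]\label{p:effective}
Let $\delta=\alpha/40$. There are a deterministic $C_*$ and a random scale $L_0=(C\fN)^{-C}$ with the following property. Let
\[
L\le L_0,\qquad L\le R\le L^{1-2\alpha}.
\]
Suppose that a solution exists on $J=[t-C_*R^2,t]\subset(0,1]$ and satisfies there
\begin{equation}\label{e:hyp}
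[U]_{L,J}\le1,\qquad|u|\le L^{-1},\qquad|B|\le(LR)^{-1}.
\end{equation}
Then at every point $z=(t,x)$, with the sum running over $r=2^{-i}R\in[L,R]$,
\begin{align}
\sum_rr\|F\|_r&\lesssim RL^{-q}+L^{\delta-1},\label{e:sum}\\
|u-u_R|+R^2|\cL u_R|&\lesssim R^2\big(L^{-q}+\|B\|_\infty\big)+RL^{\delta-1},\label{e:coarse}\\
\sup_{z'\in Q(z,2r)}|u(z')-u(z)|&\lesssim r/L\qquad\text{for }L\le r\le R.\label{e:osc}
\end{align}
If in addition $R\ge L^{1-\alpha/2}$, put $\ell=\sqrt{LR}$. Then there is a scale $r_0\in[L,\ell]$ such that $w=u_{r_0}$ satisfies
\begin{equation}\label{e:homog}
\|F-\cH(w,\nabla w)\|_\ell(z)\le\frac{L^\delta}{LR},\qquad
\sup_{z'\in Q(z,\ell)}|\nabla w(z')-\nabla u_\ell(z)|\le L^{\delta-1}.
\end{equation}
\end{proposition}

\begin{proof}
Each of the finitely many steps below moves the left end of the time interval to the right by a bounded multiple of $R^2$. This determines $C_*$.

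Lemma~\ref{l:calculus} gives the pathwise bounds
\begin{equation}\label{e:pathwise}
\|F\|_r\preceq L^{\alpha-2}\quad(r\ge L),\qquad|K_L*F|\le\nn{\cK_L(\sigma(U)\Xi)}_L\preceq L^\alpha .
\end{equation}
By \eqref{e:hyp}, we have $|u(t',x)-u(t',x')|\le1+|x-x'|/L$ for $t'\in J$. Together with $\partial_tu_r=\Delta u_r+\rho_r*\cL u$, this gives for $r\ge L$
\begin{equation}\label{e:Lipschitz}
|D^j\nabla u_r|\lesssim L^{-1}r^{-|j|},\qquad|\partial_tu_r|\lesssim(Lr)^{-1}+\|\cL u\|_r .
\end{equation}
In particular $[\cT u_r]_L\lesssim1$ if $L_0$ is small.

In Parts 1--3 we assume $R\ge L^{1-\alpha/2}$ and set $\eps=(L/R)^{1/2}$. Then
\begin{equation}\label{e:eps}
L^\alpha\le\eps\le L^{\alpha/4},\qquad\ell=L/\eps,\qquad R=L/\eps^2,\qquad L^2|B|\le\eps^2,\qquad L^{2-q}\le\eps^2 .
\end{equation}

\step{Part 1: Expansion around a local average.}
Let $1\le s_0\le\eps^{-1}$, $r_0=s_0L$ and $w=u_{r_0}$. Write $V=\cT w$ and $W=U-V$. By \eqref{e:decomposition} and Lemma~\ref{l:calculus}, $\nn W_L\preceq s_0^2\eps$. Taylor's formula with integral remainder holds for composition with modelled distributions, and $[V+\vartheta W]_L\lesssim1$ for $\vartheta\in[0,1]$. Hence
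\[
\nn{\sigma(U)-\sigma(V)}_L\preceq s_0^2\eps,\qquad\nn{\sigma(U)-\sigma(V)-D\sigma(V)W}_L\preceq s_0^4\eps^2 .
\]
Inserting the first bound into \eqref{e:decomposition} gives $\nn{W-\cK_{r_0}(\sigma(V)\Xi)}_L\preceq s_0^4\eps^2$. We multiply by $\Xi$ and reconstruct, and obtain
\begin{align}
L^2\|F-\sigma(w)\xi\|_L&\preceq s_0^2\eps^2,\label{e:exp1}\\
L^2\|F-\sigma(w)\xi-\cQ_{r_0}(w)\|_L&\preceq s_0^4\eps^3.\label{e:exp2}
\end{align}

\step{Part 2: The first-order term averages out.}
Suppose that for some $\theta\in[\eps^2,\eps]$ we know
\begin{equation}\label{e:boot}
L^2\|\cL u\|_{sL}\preceq\eps s^{-3/2}+\theta\qquad\text{for }1\le s\le\eps^{-2}.
\end{equation}
By \eqref{e:pathwise} this is true for $\theta=\eps$. Write $w$ as $u_R$ plus dyadic increments at the scales $s'L$, where $s_0\le s'\le\eps^{-2}$. By \eqref{e:increment}, the increment at scale $s'L$ contributes at most a constant times $\min\{s^2,ss'\}L^2\|\cL u\|_{s'L}$ to $E_w(sL)$. By \eqref{e:Lipschitz}, the contribution of $u_R$ is $\preceq\theta s^2$. Summing over $s'$, we get for $0<s\lesssim\eps^{-1}$
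\begin{equation}\label{e:flat}
E_w(sL)\preceq\eps s_0^{-3/2}\min\{s^2,ss_0\}+\theta s^2 .
\end{equation}
The same decomposition gives
\begin{equation}\label{e:derivatives}
L^{|j|}|D^jw|\preceq s_0^{2-|j|}\big(\eps s_0^{-3/2}+\theta\big)\qquad\text{for }|j|\in\{2,3\}.
\end{equation}

We insert \eqref{e:flat} into Lemma~\ref{l:freeze}. For $h=s'L\ge L$ we have $L^2h^{\alpha-2-\kappa}\preceq\eps(s')^{-3/2}$, because $\alpha\le\frac12$. The scales $h<L$ form a convergent geometric series, because $\kappa<\alpha$. The result is
\begin{equation}\label{e:firstorder}
L^2\|\sigma(w)\xi\|_{sL}\preceq\eps s^{-3/2}+\eps^2s_0^{-1}+\eps\theta s^{1/2}\qquad\text{for }1\le s\le\eps^{-1}.
\end{equation}
Take $s_0=1$ and use \eqref{e:exp1}. For $s\le\theta^{-1/2}$ we get
\[
L^2\|\cL u\|_{sL}\preceq\eps s^{-3/2}+\eps^2+\eps\theta^{3/4}.
\]
By \eqref{e:monotone}, the case $s=\theta^{-1/2}$ implies the same bound for larger $s$. Thus \eqref{e:boot} holds with $\max\{\eps^2,\eps\theta^{3/4}\}$ in place of $\theta$. Starting from $\theta=\eps$, one application gives $\theta=\eps^{7/4}$ and a second gives $\theta=\eps^2$. From now on \eqref{e:boot}--\eqref{e:firstorder} are used with $\theta=\eps^2$.

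\step{Part 3: The second-order term.}
Choose $s_0$ comparable to $\eps^{-1/5}$, such that $r_0$ is a power of two. Fix a point $z'$ and let $P=P_{z'}$ and $p=\nabla w(z')$. By \eqref{e:derivatives}, we have $\nn{\cT(w-P)}_L\preceq s_0^2\eps$ on $Q(z',Cr_0)$. Lemma~\ref{l:calculus} and \eqref{e:Hbounds} then give
\[
L^2\|\cQ_{r_0}(w)-\cQ_{r_0}(P)\|_{r_0}(z')\preceq s_0^4\eps^3,\qquad
L^2\sup_{Q(z',r_0)}|\cH(w,\nabla w)-\cH(P,p)|\preceq s_0^2\eps^3 .
\]
By \eqref{e:second} and $q\ge1$,
\[
L^2\|\cQ_{r_0}(P)-\cH(P,p)\|_{r_0}(z')\preceq L^{2-q}s_0^{-q}\le\eps^2s_0^{-1}.
\]
These three estimates bound $\|\cQ_{r_0}(w)-\cH(w,\nabla w)\|_{r_0}$ uniformly in $z'$. We pass to scale $\ell$ by \eqref{e:monotone}, and add \eqref{e:exp2} and \eqref{e:firstorder} with $s=\eps^{-1}$. This yields
\[
L^2\|F-\cH(w,\nabla w)\|_\ell\preceq\eps^2\big(s_0^4\eps+s_0^{-1}+\eps^{1/2}\big)\lesssim\eps^{11/5}\le\frac LR\,L^{\alpha/20}.
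\]
Next, \eqref{e:boot} gives for the dyadic sum
\begin{equation}\label{e:lowsum}
\sum_{L\le r\le\ell}r\|\cL u\|_r\preceq\eps L^{-1}.
\end{equation}
Hence $|\nabla w-\nabla u_\ell|\preceq\eps L^{-1}$ by \eqref{e:increment}. By \eqref{e:derivatives} with $s_0=\eps^{-1}$, the oscillation of $\nabla u_\ell$ on $Q(z,\ell)$ obeys the same bound.

We have used $\preceq$ a fixed finite number of times. We can therefore choose $\kappa$ so that $C_0\kappa\le\alpha/80$ in every instance, and then $L_0$ so that $C\fN^CL_0^{\alpha/80}\le1$. This proves \eqref{e:homog}.

\step{Part 4: The remaining bounds.}
If $R\le L^{1-\alpha/2}$, then \eqref{e:sum} follows from \eqref{e:pathwise}, since $RL^{\alpha-2}\le L^{\alpha/2-1}$. Otherwise we use \eqref{e:lowsum} and $\ell|B|\le\eps L^{-1}$ for the scales $r\le\ell$. For $r\ge\ell$ we use
\[
\|F\|_r\lesssim\|F\|_\ell\lesssim L^{-q}+L^\delta(LR)^{-1},
\]
which follows from \eqref{e:homog}, \eqref{e:Hbounds} and \eqref{e:Lipschitz}. This proves \eqref{e:sum}.

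The bound \eqref{e:coarse} follows from \eqref{e:sum}, \eqref{e:split}, \eqref{e:increment} and the second bound in \eqref{e:pathwise}. Finally, $RL^{-q}\le L^{-1}$, so $\sum_rr\|\cL u\|_r\lesssim L^{-1}$. This gives $|u-u_r|\lesssim r/L$ in the same way. By \eqref{e:Lipschitz} it also gives $r|\nabla u_r|+r^2|\partial_tu_r|\lesssim r/L$, and \eqref{e:osc} follows.
\end{proof}

\section{Proof of main Theorems}\label{s:proofs}

We first show that a bound on the supremum norm implies the hypotheses of Proposition~\ref{p:effective}. This is done by induction from small to large scales, and the proposition itself supplies the induction step. Theorem~\ref{t:global} then needs only the size of the effective drift. Theorem~\ref{t:blowup} uses its precise form \eqref{e:homog}.

The natural length scale of a solution of size $M\ge1$ is
\[
R_M=\begin{cases}M^{1-\frac1{2\alpha}}&\text{if }\nu=0,\\[2pt]
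\min\big\{M^{1-\frac1{2\alpha}},M^{-\frac{m-1}2}\big\}&\text{if }\nu=1.\end{cases}
\]
The two entries of the minimum coincide when $m=m_*$.

\begin{lemma}[Interior regularity]\label{l:interior}
There are a deterministic $c\in(0,1)$ and a random $M_0=(C\fN)^C$ with the following property. Let $M\ge M_0$ and $0<S\le R_M$. Suppose that a solution exists on $[t-S^2,t]\subset[0,1]$ and satisfies $|u|\le M$ there. Then, for $L=cS/M$,
\[
[U]_{L,[t-S^2/2,t]}\le1,
\]
and the hypotheses of Proposition~\ref{p:effective} hold at time $t$ for every $R\in[L,cS]$.
\end{lemma}

\begin{proof}
Let $A\ge1$ be a constant to be fixed below, and set
\[
L_i=2^{-i}L,\qquad R_i=AML_i=Ac\,2^{-i}S,\qquad I_i=\big[t-\big(\tfrac34-4^{-i-1}\big)S^2,\,t\big].
\]
Since $S\le R_M$, we have $M\le L_i^{-1}$ and
\begin{equation}\label{e:parameters}
R_iL_i^{2\alpha-1}\le AML^{2\alpha}\le Ac^{2\alpha},\qquad L_iR_i|B|\le Ac^2 .
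\end{equation}
As $U\in\cD^\gamma$ on $[t-\frac34S^2,t]$, the bound $[U]_{L_i,I_i}\le1$ holds for all large $i$. Suppose that it holds for some $i\ge1$. The left ends of $I_i$ and $I_{i-1}$ differ by $\frac34\,4^{-i}S^2$. So if $c$ is small in terms of $A$, and $M_0\ge L_0^{-1}$, Proposition~\ref{p:effective} applies with $(L_i,R_i)$ at every time in $I_{i-1}$.

Write $u_{L_i}$ as $u_{R_i}$ plus dyadic increments, and use $|D^ju_{R_i}|\lesssim MR_i^{-|j|}$. By \eqref{e:increment}, \eqref{e:sum} and \eqref{e:parameters}, on $I_{i-1}$,
\begin{align*}
[\cT u_{L_i}]_{2L_i}&\lesssim\sum_{1\le|j|\le3}L_i^{|j|}\|D^ju_{L_i}\|_\infty
\lesssim\frac{ML_i}{R_i}+L_iR_i\big(L_i^{-q}+\|B\|_\infty\big)+L_i^\delta\\
&\lesssim A^{-1}+Ac^{2\alpha}+M^{-\delta}.
\end{align*}
By Lemma~\ref{l:calculus}, the other two terms in \eqref{e:decomposition} with $r=L_i$ have norms $\preceq L_i^\alpha$ and $\lesssim Ac^2$ at scale $L_i$. The same holds at scale $2L_i$, since increments over distances between $L_i$ and $2L_i$ are controlled by the pointwise bounds. Choose $A$ large, then $c$ small, then $M_0$ large. We obtain $[U]_{L_{i-1},I_{i-1}}\le1$, and downward induction proves the first claim. The second follows from \eqref{e:parameters} with $i=0$, provided $C_*c^2\le\frac12$.
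\end{proof}

A bounded solution therefore has bounded H\"older norms away from time zero. Consequently,
\begin{equation}\label{e:continuation}
T_*\le1\quad\Longrightarrow\quad\sup_{t<T_*}\|u(t)\|_\infty=\infty .
\end{equation}

\begin{corollary}[Small times]\label{c:small}
Let $M\ge M_0$. Suppose that a solution satisfies $|u|\le M$ on $[t_0,t]\subset[0,1]$, where $t-t_0\le R_M^2$. Then
\[
\|u(t)-e^{(t-t_0)\Delta}u(t_0)\|_\infty\lesssim M\big(\sqrt{t-t_0}/R_M\big)^\delta .
\]
\end{corollary}

\begin{proof}
Let $S=2^{-i}\sqrt{t-t_0}$ with $i\ge1$. At each time in $[t_0+S^2,t_0+4S^2]$ apply Lemma~\ref{l:interior} and \eqref{e:coarse} with $R=cS$. This gives
\[
|u-u_R|+S^2|\cL u_R|\lesssim M\big(S^{2\alpha}M^{1-2\alpha}+\nu S^2M^{m-1}+S^\delta\big)\lesssim M(S/R_M)^\delta .
\]
By Duhamel's formula for $u_R$, the same bound holds for $u(t_0+4S^2)-e^{3S^2\Delta}u(t_0+S^2)$. Sum over $i$, using that the heat semigroup is a contraction and that $u$ is continuous at $t_0$.
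\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:global}]
It suffices to prove \eqref{e:cdfi} and \eqref{e:linear} for $t<T_*$. Then $T_*>1$ by \eqref{e:continuation}. By stationarity the same holds almost surely from every integer starting time, so all solutions are global.

\step{Step 1: The undamped case.}
Here $R_M=1$. Let $M=\max\{2\|u(t_0)\|_\infty,M_0\}$. As long as $|u|\le M$, Corollary~\ref{c:small} gives
\[
\|u(t)\|_\infty\le\tfrac12M+CM(t-t_0)^{\delta/2}.
\]
The level $M$ is therefore not reached during a time interval of deterministic length. Finitely many repetitions prove \eqref{e:linear} with $\fM=M_0$.

\step{Step 2: Damping halves a large solution.}
Let $\nu=1$ and $m>m_*$, so that $R_M^2=M^{1-m}$. Let $M\ge M_0$ and $A\ge1$. Suppose that $|u|\le M$ on $[t-(A+1)M^{1-m},t]\subset[0,1]$. We apply Lemma~\ref{l:interior} with $S=R_M$ at each time in $I=[t-AM^{1-m},t]$, and take $R=\eta S$ with $c/M\le\eta\le c$. By \eqref{e:osc} and \eqref{e:sum}, the function $v=u_R$ satisfies $|u-v|\lesssim\eta M$ on $I$, and
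\[
\cL v=-|v|^{m-1}v+g,\qquad|g|\lesssim M^m\big(\eta+M^{1-\alpha(m+1)}+\eta^{-1}M^{-\delta}\big).
\]
The first term in this bound comes from commuting the damping with the mollification. The second is $L^{-q}$, and $1-\alpha(m+1)<0$ because $m>m_*$.

At a spatial maximum of $|v|$ we have $v\cdot\Delta v\le0$. Thus $y=\|v\|_\infty$, as a function of time, satisfies $\dot y\le-y^m+\|g\|_\infty$ almost everywhere. Comparison for this ODE gives
\[
\|v(t)\|_\infty\le\big((m-1)A\big)^{-\frac1{m-1}}M+\|g\|_\infty^{1/m}.
\]
Fix $A$ large and $\eta$ small. Then $\|u(t)\|_\infty\le M/2$ whenever $M\ge\fM:=\max\{M_0,C\}$, for a deterministic $C$.

\step{Step 3: Iteration.}
Let $M\ge\fM$ be so large that $(A+1)\sum_{i\ge0}(2^iM)^{1-m}\le t$. Suppose that $\|u(t)\|_\infty>M/2$. By Step~2 there is a time $t_1\in[t-(A+1)M^{1-m},t]$ with $\|u(t_1)\|_\infty>M$. Repeat the argument at $t_1$ with $2M$, and so on. We obtain times $t_i\in[0,t]$ with $\|u(t_i)\|_\infty\to\infty$, which contradicts the continuity of $u$. Hence $\|u(t)\|_\infty\le M/2$, and \eqref{e:cdfi} follows.
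\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:blowup}]
Now $1<q<2$. We index components and noises by $0,\dots,d$. We write $e_j$ for the basis vectors of $\R^{d+1}$ and $p_j$ for the rows of $p$. Put
\[
a=\frac{2\alpha}{1-2\alpha},\qquad\text{so that}\qquad q(a+1)=a+2=am_*,\qquad R_M=M^{-1/a}.
\]
Let $\nu_*=\nu$ if $m=m_*$, and $\nu_*=0$ otherwise.

\step{Step 1: A self-similar solution.}
For $t\le0$ and $(t,x)\ne0$ define
\[
\lambda=(|x|^2-t)^{1/2},\qquad\omega=x/\lambda,\qquad\Phi(t,x)=\lambda^{-a}(1,\omega)\in\R^{d+1}.
\]
The vector $\omega$ ranges over the closed unit ball. We have $\nabla\lambda=\omega$, $\nabla\omega=(\mathrm{Id}-\omega\otimes\omega)/\lambda$ and $\partial_t\lambda=-1/(2\lambda)$. So there are smooth functions $f$ and $g_j$ on $\R^d$ with
\[
\cL\Phi+\nu_*|\Phi|^{m-1}\Phi=\lambda^{-a-2}f(\omega),\qquad\nabla\Phi_j=\lambda^{-a-1}g_j(\omega).
\]
The identity $x=\Phi_0^{-1-1/a}(\Phi_1,\dots,\Phi_d)$ shows that $\nabla\Phi$ has rank $d\ge2$. At each point of the closed unit ball, at least two of the $g_j$ are therefore nonzero. Hence for every $i$ there are functions $\chi_{ij}\in C_c^\infty(\{g_j\ne0\})$, $j\ne i$, whose sum equals one on that ball.

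For $y=(y_0,y')$ with $y_0>0$ put
\[
b_j(y)=\sum_{i\ne j}\big(\chi_{ij}f_i|g_j|^{-q}\big)(y'/y_0)\,e_i ,
\]
and put $b_j(y)=0$ for $y_0\le0$. Then $b_j$ is smooth away from the origin, homogeneous of degree zero, and orthogonal to $e_j$. By construction,
\begin{equation}\label{e:profile}
\cL\Phi=\bar H(\Phi,\nabla\Phi),\qquad\text{where}\quad\bar H(y,p)=\sum_jb_j(y)|p_j|^q-\nu_*|y|^{m-1}y .
\end{equation}

\step{Step 2: Choice of $\sigma$.}
Let $\tilde b_j$ be $b_j$ times a smooth cutoff which vanishes near the origin and equals one for $|y|\ge1$. Define
\[
\sigma_j(y)=e_j\cos y_j-\frac2{c_0}\tilde b_j(y)\sin y_j,\qquad c_0=\int G(z)\,\cC_0(z)(1-\cos x_1)\,dz .
\]
The constant $c_0$ is positive, and it is finite because $0<q<2$. Assumption~\ref{a:sigma} holds. We claim that
\begin{equation}\label{e:Hexplicit}
\cH(y,p)=\sum_j|p_j|^q\Big(\tilde b_j(y)(1+\cos2y_j)+\frac{c_0}2e_j\sin2y_j\Big)+O\big(1+\jb y^{-1}|p|^q\big).
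\end{equation}

To see this, freeze $\tilde b_j$ at its value at $y$. This changes $D\sigma_j(y)$ by $O(\jb y^{-1})$, and it changes the second difference in \eqref{e:H} by $O(\jb y^{-1}\min\{|px|^2,|px|\})$. By \eqref{e:shell} and $1<q<2$, the total change is $O(\jb y^{-1}|p|^q)$. After freezing, the second difference equals $(\cos(p_j\cdot x)-1)\sigma_j(y)$. Assumption~\ref{a:power} and scaling give
\[
\int K(z)\big(\cos(p_j\cdot x)-1\big)\cC(dz)=-c_0|p_j|^q+O(1).
\]
Finally, the frozen $\sigma_j$ depends only on $y_j$, and its $j$-th component is $\cos y_j$. Therefore
\[
D\sigma_j\,\sigma_j=-e_j\sin y_j\cos y_j-\frac2{c_0}\tilde b_j\cos^2y_j ,
\]
and \eqref{e:Hexplicit} follows.

\step{Step 3: Linearisation.}
For $t\in[-1,-\frac14]$ we have $|\nabla\Phi|\lesssim|\Phi|\lesssim1$. On this interval put
\[
\cA h=\partial_y\bar H(\Phi,\nabla\Phi)h+\partial_p\bar H(\Phi,\nabla\Phi)\nabla h .
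\]
The coefficients of $\cA$ are continuous, and by homogeneity they are $O(\jb x^{-1})$. For $|h|\lesssim1$ and $e=|h|+|\nabla h|$ we have
\begin{equation}\label{e:taylor}
|\bar H(\Phi+h,\nabla\Phi+\nabla h)-\bar H(\Phi,\nabla\Phi)-\cA h|\lesssim e^q .
\end{equation}
For the damping term this holds because $m_*\ge q$. For the other terms we distinguish two cases. If $|\nabla\Phi|\lesssim e$, each of the three expressions on the left is $O(e^q)$. If $e$ is at most a small multiple of $|\nabla\Phi|$, then $|h|\le|\Phi|/2$, and Taylor's formula gives the bound $e^q+|\nabla\Phi|^{q-2}e^2\lesssim e^q$.

Let $\cE(t,s)$ be the propagator of $\cL-\cA$ on bounded continuous functions. Duhamel's formula and Gronwall's inequality give
\begin{equation}\label{e:propagator}
\|\cE(t,s)h\|_\infty+(t-s)^{1/2}\|\nabla\cE(t,s)h\|_\infty\lesssim\|h\|_\infty ,\qquad
\|\cE(t,s)-e^{(t-s)\Delta}\|\lesssim(t-s)^{1/2}.
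\end{equation}
These bounds use only that the coefficients are bounded.

Let $\mathcal X=C_0(\R^d;\R^{d+1})\times C_b(\R^d;\R^{d+1})$, where functions in $C_0$ vanish at infinity. The two components will describe the perturbation near to and far from the explosion point. Put $\Lambda h=2^{-a}h(\cdot/2)$, and define an operator on $\mathcal X$ by
\[
\cS(h,h')=\big(\Lambda\,\cE(-\tfrac14,-1)h,\ \Lambda e^{3\Delta/4}h'\big).
\]
By Duhamel's formula, $\cE(-\frac14,-1)-e^{3\Delta/4}$ maps the unit ball to a set of uniformly Lipschitz functions which are uniformly $O(\jb x^{-1})$. It is therefore compact. So $\cS$ is a compact perturbation of an operator of norm at most $2^{-a}$. Outside the disc of radius $2^{-a}$, its spectrum consists of isolated eigenvalues of finite multiplicity.

\step{Step 4: One dyadic time step.}
Let $n_0$ be large, depending on $\fN$, and let $T=4^{-n_0}$. For $n\ge n_0$ put $M=2^{an}$ and
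\[
u^n(t,x)=M^{-1}u(T+4^{-n}t,2^{-n}x),\qquad t\in[-1,-\tfrac14].
\]
Fix a smooth $\zeta\colon\R^d\to[0,1]$ which equals one for $|x|\le1$ and vanishes for $|x|\ge2$, and put $\zeta_n=\zeta(2^{-n}\cdot)$. Let $\bar\zeta_n$, $\Phi^n$ and $\cA_n$ be the periodisations of $\zeta_n$, $\zeta_n\Phi$ and $\zeta_n\cA$, with period $2^{n+1}\pi$. Define
\[
h_n=u^n(-1)-\Phi^n(-1),\qquad\bh_n=\big(\zeta_nh_n,(1-\bar\zeta_n)h_n\big)\in\mathcal X .
\]
The norms of $h_n$ and $\bh_n$ are comparable. We claim that there are deterministic $\eps_0,\delta_1>0$ with the following property. If the solution exists up to time $T-4^{-n}$ and $\|\bh_n\|\le\eps_0$, then it exists up to time $T-4^{-n-1}$, and
\begin{align}
\sup_{t\in[-1,-1/4]}\|u^n(t)-\Phi^n(t)\|_\infty&\lesssim\|\bh_n\|+2^{-\delta_1n},\label{e:close}\\
\|\bh_{n+1}-\cS\bh_n\|&\lesssim\|\bh_n\|^q+2^{-\delta_1n}.\label{e:return}
\end{align}

Let $\delta'$ be the minimum of $\delta$, of $1/a$ and, if $\nu\ne\nu_*$, of $m_*-m$. Put $\tau=M^{-\delta'/3}$, so that $\tau^{-2}M^{-\delta'}=\tau$. Let $C_1=1+\sup_{t\le-1/4}\|\Phi(t)\|_\infty$. We work on an interval $[-1,t']$ on which $u^n$ exists and $|u^n|\le C_1$. For $t\le t_1:=-1+\tau^2$, Corollary~\ref{c:small} and the smoothness of $\Phi^n$ give
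\begin{equation}\label{e:layer}
u^n(t)-\Phi^n(t)=e^{(t+1)\Delta}h_n+O(\tau^\delta).
\end{equation}

At later times we apply Lemma~\ref{l:interior} with the bound $C_1M$, with $S=\tau2^{-n}$ and with $R=cS$. Then $L\le M^{-1}$ and $R/L=C_1M$. Also $L^{-\alpha/2}\lesssim\tau^{-1}M^{1/4}$, so $R\ge L^{1-\alpha/2}$ and \eqref{e:homog} is available. Let $v=u_\ell$. By \eqref{e:osc} and \eqref{e:homog}, on $Q(z,\ell)$,
\[
|u-v(z)|+|w-v(z)|\lesssim M^{1/2},\qquad|\nabla w-\nabla v(z)|\le M^{-\delta}L^{-1}.
\]
Convolving the identity $\nabla e^{2\mathrm iw_j}=2\mathrm i\nabla w_j\,e^{2\mathrm iw_j}$ with $\rho_\ell$, we deduce
\[
|\nabla v_j(z)|\,|\rho_\ell*e^{2\mathrm iw_j}(z)|\lesssim\ell^{-1}+M^{-\delta}L^{-1}\lesssim M^{-\delta}L^{-1}.
\]
Since $q\ge1$ and $|\nabla v|\lesssim L^{-1}$, this controls the oscillating terms in \eqref{e:Hexplicit}. If $|v(z)|\ge M^{3/4}$, then $\tilde b_j(w)=b_j(v(z))+O(M^{-1/4})$ on $Q(z,\ell)$, and we get
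\[
\rho_\ell*\cH(w,\nabla w)(z)=\sum_jb_j(v(z))|\nabla v_j(z)|^q+O(M^{-\delta}L^{-q}).
\]
By \eqref{e:Hbounds}, the same holds at all other points with the additional error $O(|\nabla v(z)|^q)$. Moreover, $\rho_\ell*B=-\nu|v|^{m-1}v+O(\nu M^{m-1/2})$.

Let $v^n$ be obtained from $v$ by the same rescaling as $u^n$. We have $L^{-q}\le(LR)^{-1}\lesssim\tau^{-2}M4^n$, and the damping coefficient becomes $\nu M^{m-m_*}$. Hence $|u^n-v^n|\lesssim M^{-1/2}$, $|\nabla v^n|\lesssim\tau^{-1}$, and by \eqref{e:homog}
\[
\cL v^n=\bar H(v^n,\nabla v^n)+O(\tau)+O\big(1_{\{|v^n|\le M^{-1/4}\}}|\nabla v^n|^q\big).
\]
It follows that $h=v^n-\Phi^n$ satisfies
\begin{equation}\label{e:perturbation}
\cL h=\cA_nh+O\big((|h|+|\nabla h|)^q+\tau\big)\qquad\text{on }[t_1,t'].
\end{equation}
Indeed, for $|x|\le2^n$ we use \eqref{e:profile}, \eqref{e:taylor} and the inequality $|\nabla v^n|\lesssim|\nabla h|+|h|+|v^n|$. In the rest of the fundamental domain, $\Phi^n$ and its derivatives are $O(M^{-1})$, and the coefficients of $\cA_n$ are $O(2^{-n})$. There we simply use $|\bar H(v^n,\nabla v^n)|\lesssim(|v^n|+|\nabla v^n|)^q$.

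Let $\cE_n$ be the propagator of $\cL-\cA_n$. It satisfies \eqref{e:propagator} uniformly in $n$. The quantity
\[
Y(t')=\sup_{t_1\le t\le t'}\big(\|h(t)\|_\infty+(t-t_1)^{1/2}\|\nabla h(t)\|_\infty\big)
\]
is continuous in $t'$. Since $q<2$, Duhamel's formula for \eqref{e:perturbation} and \eqref{e:layer} give $Y\lesssim\|h_n\|_\infty+\tau^\delta+Y^q$. Since $q>1$, it follows that $Y\lesssim\|h_n\|_\infty+\tau^\delta$, if $\eps_0$ is small and $n_0$ is large. In particular $|u^n|\le C_1-\frac12$ on $[-1,t']$. By continuity and \eqref{e:continuation} we may take $t'=-\frac14$. This proves \eqref{e:close}, with $2^{-\delta_1n}=\tau^\delta$.

Using Duhamel's formula once more, together with \eqref{e:layer} and \eqref{e:propagator}, we get
\[
u^n(-\tfrac14)-\Phi^n(-\tfrac14)=\bar h(-\tfrac14)+O\big(\|h_n\|_\infty^q+\tau^\delta\big),\qquad\bar h(t)=\cE_n(t,-1)h_n .
\]
Both $(\cL-\cA)(\zeta_n\bar h)$ and $\cL((1-\bar\zeta_n)\bar h)$ are $O(2^{-n}(|\bar h|+|\nabla\bar h|))$, and $2^{-n}\le\tau$. By self-similarity, $h_{n+1}=\Lambda(u^n(-\frac14)-\Phi^n(-\frac14))$ and $\zeta_{n+1}=\zeta_n(\cdot/2)$. These facts prove \eqref{e:return}.

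\step{Step 5: Choice of the initial datum.}
Choose $\vartheta\in(\max\{2^{-a},2^{-\delta_1}\},1)$ such that $\cS$ has no spectrum on the circle of radius $\vartheta$. Let $\pi_u$ and $\pi_s$ be the spectral projections for the exterior and the interior of this circle. The range $\mathcal X_u$ of $\pi_u$ is finite-dimensional and contained in $C_0\times\{0\}$. For some $\vartheta_-<\vartheta<\vartheta_+$ we have
\begin{equation}\label{e:dichotomy}
\|\cS^i\pi_s\|\lesssim\vartheta_-^i,\qquad\|\cS^{-i}\pi_u\|\lesssim\vartheta_+^{-i}\qquad(i\ge0).
\end{equation}
By density, $\pi_u$ maps $C_c^\infty\times\{0\}$ onto $\mathcal X_u$. Let $\iota$ be a linear right inverse. If $n_0$ is large, every $\varphi\in\mathcal X_u$ determines a smooth initial datum with $\bh_{n_0}=\iota\varphi$. We restrict to $\|\varphi\|\le\vartheta^{n_0}$.

Let $\chi\colon[0,\infty)\to[0,1]$ be continuous, equal to one on $[0,1]$ and to zero on $[2,\infty)$. Define successively
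\[
\bg_n(\varphi)=(\bh_{n+1}-\cS\bh_n)\prod_{i=n_0}^n\chi\big(\vartheta^{-i}\|\bh_i\|\big),
\]
with $\bg_n=0$ as soon as one of the cutoffs vanishes. By Step~4, $\bh_{n+1}$ is defined whenever $\|\bh_i\|<3\vartheta^i$ for all $i\le n$. Together with the continuous dependence on the initial datum, this shows that $\bg_n$ is well defined and continuous in $\varphi$. By \eqref{e:return} and $q>1$,
\[
\|\bg_n\|\le o(1)\,\vartheta^n,
\]
where $o(1)\to0$ as $n_0\to\infty$, uniformly in $n$ and $\varphi$. For large $n_0$, \eqref{e:dichotomy} and Brouwer's theorem therefore give a solution of
\[
\varphi=-\sum_{i\ge n_0}\cS^{n_0-i-1}\pi_u\bg_i(\varphi),
\]
and it satisfies $\|\varphi\|\le o(1)\vartheta^{n_0}$.

For this $\varphi$ define $\tilde\bh_{n_0}=\iota\varphi$ and $\tilde\bh_{n+1}=\cS\tilde\bh_n+\bg_n$. Then
\[
\tilde\bh_n=\cS^{n-n_0}\pi_s\iota\varphi+\sum_{n_0\le i<n}\cS^{n-i-1}\pi_s\bg_i-\sum_{i\ge n}\cS^{n-i-1}\pi_u\bg_i ,
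\]
so $\|\tilde\bh_n\|\le o(1)\vartheta^n$ by \eqref{e:dichotomy}. By induction on $n$, all cutoffs equal one and $\bh_n=\tilde\bh_n$. The solution thus exists on $[0,T)$, and \eqref{e:close} gives
\[
\|u(t)-\zeta\,\Phi(t-T,\cdot)\|_\infty\le o(1)\,(T-t)^{-a/2}.
\]
Since $\|\zeta\,\Phi(t-T,\cdot)\|_\infty$ is comparable to $(T-t)^{-a/2}$ and $\frac a2=\frac\alpha{1-2\alpha}$, the proof is complete.
\end{proof}

\end{document}
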